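\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PML}{\mathrm{PML}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\minus}{\smallsetminus}

\begin{document}

\title{Subword complexes and spheres of $k$-laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \emph{$k$-lamination} on a surface is a geodesic current in which no
$k+1$ leaves cross pairwise and no leaf is trivial.  On a polygon the
projective $k$-laminations form a subword complex, which is a sphere by
the theorem of Knutson and Miller.  For $k=1$ they form Thurston's
sphere.  We prove that they form a sphere for every $k$, on every compact
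oriented surface of genus $g$ with $b\geq1$ boundary components and
$3g+b\geq6$, with any number of marked boundary points.  For the five
remaining bordered surfaces of negative Euler characteristic we obtain a
cell-like image of a sphere.  As an application, the contractibility
theorem of Harer and Hatcher for arc complexes is extended to
multitriangulations.
\end{abstract}

\maketitle

\section{Introduction}

Knutson and Miller proved that every subword complex is a ball or a
sphere \cite{KM}.  In type~$A$ the spheres come from a single family.
Let $\Delta_{N,k}$ be the complex of sets of diagonals of an $N$-gon in
which no $k+1$ cross pairwise, where diagonals too short to occur in such
a crossing are omitted.  It is a spherical subword complex \cite{PP,Stu},
and every spherical subword complex of type~$A$ is a link in some
$\Delta_{N,k}$ \cite{CLS}.  For $k=1$ it is dual to the associahedron,
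and it is the simplest case of another sphere theorem: the projective
measured laminations on a surface form Thurston's sphere \cite{FLP}.

One theorem allows any $k$ but only a disc.  The other allows any surface
but only $k=1$.  Is there a sphere for every surface and every $k$?

There is a natural candidate.  A measured lamination is a geodesic
current whose support contains no two crossing geodesics \cite{Bon}.  Let
$\PML_k(S)$ be the space of projective currents on $S$ whose support
contains no $k+1$ pairwise crossing geodesics.  Leaves may end at marked
boundary points, and trivial leaves along the boundary are omitted
(Definition~\ref{d:lam}).  Suppose that $S$ is compact and oriented, with
genus $g$, Euler characteristic $\chi<0$, and $b\geq1$ boundary
components.  Let there be $n\geq0$ marked points, and let $u$ boundary
components be unmarked.  Our main result, Theorem~\ref{t:main}, says that
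if $3g+b\geq6$, then for every $k\geq1$
\begin{equation}\label{e:d}
 \PML_k(S)\ \cong\ \mathbb{S}^{\,d-1},\qquad\text{where}\quad
 d=k(n-u)-k(2k+1)\chi .
\end{equation}
Thus, with no marked points, Thurston's sphere is the first of an
increasing sequence of spheres of currents, all preserved by the mapping
class group.  Putting $\chi=1$ and $u=0$ in \eqref{e:d} gives the
dimension of $\Delta_{n,k}$.  For the five pairs $(g,b)$ with $\chi<0$
and $3g+b<6$ we prove less, namely that $\PML_k(S)$ is a cell-like image
of $\mathbb{S}^{d-1}$ with the same homotopy type.  We do not treat
closed surfaces.

The proof cuts $S$ into hexagons.  For $k=1$ one records the mass of the
leaves crossing each cut.  For general $k$ we record a partition with $k$
parts, and we glue by the Robinson--Schensted--Knuth (RSK)
correspondence.  The result is a polyhedron $\Sigma$, and the
Knutson--Miller theorem, applied in each hexagon, shows that $\Sigma$ is
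a sphere.  For $k\geq2$, however, different points of $\Sigma$ can give
the same current, because a point of $\Sigma$ also remembers when several
copies of one leaf cross each other.  An entropy argument shows that it
remembers nothing else.  The map $\Sigma\to\PML_k(S)$ therefore has
contractible fibers, and Edwards' approximation theorem finishes the
proof.

Multitriangulations of surfaces were considered by Lepoutre and Pilaud
\cite{Lep}, following the theory for polygons in \cite{Jon,PS}.  The
closest topological result that we know is due to Solotko, Tung, Yang and
Zhang \cite{STYZ}: for $k=2$ and an annulus marked on one side, the
complex is a pure weak pseudomanifold.  Currents with bounded crossings
appear in the work of Reid on limits of Hitchin representations
\cite{Rei}, and in that of Pozzetti and Shi on flat structures
\cite{PoS}.  Fock and Goncharov define higher laminations as tropical
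points of moduli spaces \cite{FG}; see also \cite{Le}.  Their spaces come
with coordinates, whereas $\PML_k(S)$ is defined by the crossing
condition alone and carries the weak$^*$ topology.  The use of RSK to
control crossings in a polygon goes back to \cite{CDDSY,Kra}, and our
gluing is modeled on the decomposition of tensor products of crystals
\cite{HK}.  The counting in Lemma~\ref{l:det} is in the spirit of Birman
and Series \cite{BS}.

Section~\ref{s:lam} contains the definitions and two lemmas on currents.
Section~\ref{s:rect} develops cutting and gluing for polygons, and
Section~\ref{s:label} identifies what gluing produces on a surface.  The
sphere theorems are proved in Section~\ref{s:sphere}.  In
Section~\ref{s:arc} we deduce that the complex of multitriangulations of
$S$ is contractible, which for $k=1$ is due to Harer \cite{Har} and
Hatcher \cite{Hat}.  Section~\ref{s:open} lists some questions.

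\section{Laminations}\label{s:lam}

Fix $k\geq1$.  We write PL for piecewise linear, and manifolds other than
the surface $S$ have no boundary.

\begin{defn}
A \textbf{chord} of a cyclically ordered set $V$ is a pair of distinct
points.  Two chords \textbf{cross} if their four endpoints are distinct
and alternate.  An \textbf{$m$-crossing} is a set of $m$ pairwise
crossing chords.  A chord is \textbf{relevant} if at least $k$ points of
$V$ lie strictly on each side of it.  Otherwise it is
\textbf{irrelevant}, and its \textbf{length} is one more than the number
of points on its smaller side.

For finite $V$, a \textbf{diagram} is a nonnegative real weighting of the
chords whose support contains no $(k+1)$-crossing.  The diagrams form a
union $D(V)$ of coordinate cones.
\end{defn}

The complex $\Delta_{N,k}$ consists of the sets of relevant chords of an
$N$-element set with no $(k+1)$-crossing.  Being a spherical subword
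complex, it is a shellable sphere, and hence a PL sphere
\cite[Proposition~4.7.22]{BLSWZ}.  The $kN$ irrelevant chords lie in no
$(k+1)$-crossing.  This gives the form of the Knutson--Miller theorem that
we need.

\begin{thm}[\cite{KM,PP,Stu}]\label{t:KM}
If $|V|=N\geq2k+1$, then $\Delta_{N,k}$ is a PL sphere of dimension
$k(N-2k-1)-1$.  Consequently $D(V)$ is a PL manifold of dimension
$k(2N-2k-1)$ near any diagram that is positive on all irrelevant chords.
\end{thm}

From now on $S$ is a compact connected oriented surface with nonempty
boundary and $\chi<0$, and $M\subset\partial S$ is a finite set of marked
points.  The numbers $g,b,n,u,d$ are as in the Introduction.  Give $S$ a
hyperbolic metric with geodesic boundary, and let $\Gamma=\pi_1(S)$ act
on the universal cover $\widetilde S$.  The limit set $\Lambda$ and the
boundary lines of $\widetilde S$ together form a circle.  Its closed
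subset
\[
 \Omega=\Lambda\cup\widetilde M
\]
is cyclically ordered, and $\Gamma$ preserves the order.  A chord of
$\Omega$ with both ends in $\widetilde M$ is an \textbf{arc}.

\begin{defn}\label{d:lam}
A \textbf{current} is a locally finite $\Gamma$-invariant Borel measure
on the chords of $\Omega$.  It is a \textbf{$k$-current} if its support
contains no $(k+1)$-crossing.  A \textbf{$k$-lamination} is a $k$-current
that gives measure zero to the irrelevant chords.  The space $\PML_k(S)$
is the set of nonzero $k$-laminations, with the weak$^*$ topology, modulo
scaling.
\end{defn}

The irrelevant chords of $\Omega$ are of two kinds.  There are $kn$
orbits of \textbf{short arcs}, which join marked points at most $k$ steps
apart on a boundary line.  There are also $u$ orbits of \textbf{unmarked
lines}, which join the two ends of a boundary line without marked points.

\begin{example}
Let $M$ be empty.  Then $1$-laminations are the usual measured
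laminations in the interior of $S$, and a sum of any $k$ of them is a
$k$-lamination.  Every nonperipheral closed geodesic is a $k$-lamination
for large $k$.
\end{example}

Choose $3|\chi|$ disjoint essential paths between points of
$\partial S\minus M$ that divide $S$ into $2|\chi|$ hexagons, and call
them \textbf{cuts}.  Slide their endpoints so that the marked points of
each boundary component all lie between two consecutive endpoints.  The
lifts of the hexagons are \textbf{tiles}.  They are the vertices of a
trivalent tree on which $\Gamma$ acts freely, and $\Lambda$ is the set of
ends of this tree.

A \textbf{patch} $T$ is a finite connected union of tiles.  It divides
$\Omega$ into finitely many open and closed intervals, the \textbf{parts}
of $T$.  Each marked point in $T$ is a part.  The other parts are the
\textbf{blocks}, each consisting of the points beyond one lifted cut on
the frontier of $T$.  A chord \textbf{meets} $T$ if its ends lie in
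different parts.  For disjoint sets $A$ and $B$ we write $A\times B$ for
the set of chords joining them.  When $A$ and $B$ are parts of a patch,
$A\times B$ is a \textbf{box}.  Boxes are compact and open, they form a
basis, and their masses determine the weak$^*$ topology.  Limits over $T$
refer to the directed set of all patches.

\begin{lemma}\label{l:null}
Let $\mu$ be a $k$-current.
\begin{enumerate}
\item The chords with exactly one marked end form a null set.
\item Let $e$ be an unmarked line meeting a tile $\tau$.  There is a
patch $T\supseteq\tau$, independent of $\mu$, with the following
property.  Almost every chord that meets $\tau$, and has an end in the
same block of $T$ as an end of $e$, is equal to $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a marked point $v$.  For each lifted cut, take the mass of the chords
at $v$ whose ends it separates.  By invariance, the sum of these masses
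over the lifts of one cut is at most twice the mass of all chords
separated by a single lift.  So the total sum is finite.  A chord from
$v$ to $\Lambda$ is counted infinitely often, which proves part~1.

For part~2, order $\Omega$ linearly so that the ends $a^-$ and $a^+$ of
$e$ are its least and greatest elements.  Let $h\in\Gamma$ translate
along $e$ toward $a^+$.  The chords $\{x,a^+\}$, with $x$ in a
fundamental interval for $h$, have infinitely many disjoint translates
inside a compact set of chords.  So they are null.  It follows that the
chords sharing exactly one end with $e$ are null.

The block of $\tau$ containing $a^+$ has a least element $x_0$, and
$a^-<x_0<a^+$.  Choose $T$ so that its block containing $a^+$ lies above
$h^kx_0$.  Suppose that $\{x,y\}$ meets $\tau$, has $y$ in this block,
and shares no end with $e$.  Then
$x<hx<\dots<h^kx<y<hy<\dots<h^ky$.  Thus $k+1$ translates of the chord
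cross pairwise, and it is not in $\supp\mu$.  Treat $a^-$ in the same
way.
\end{proof}

If $I$ and $J$ are disjoint intervals, each ordered by the cyclic order,
then $(i,j)$ and $(i',j')$ in $I\times J$ cross exactly when $i<i'$ and
$j<j'$, or the reverse.  This relation is a partial order.  Sorting by
height divides any subset of $I\times J$ with no $(m+1)$-crossing into
$m$ noncrossing sets.  For a closed set of chords of $\Omega$ these sets
are Borel, because crossing is an open condition.

\begin{lemma}\label{l:det}
Let $\mu$ be a $k$-current, let $I$ be a block of a patch, and put
$J=\Omega\minus I$.  For every finite Borel partition $\mathcal N$ of
$I\times J$,
\[
 \lim_T\ \sum_{A}\ \min_{N\in\mathcal N}\mu\big((A\times J)\minus N\big)=0,
\]
where $A$ runs over the blocks of $T$ contained in $I$.
\end{lemma}

\begin{proof}
An oriented chord with both ends in $\Lambda$ is a bi-infinite path in the
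tree of tiles.  Hence $\mu$ induces a finite shift-invariant measure on
the bi-infinite nonbacktracking paths in the quotient graph.  Let $q(r)$
count the paths with $r$ edges whose cylinders have positive measure.

A path with $2r+1$ edges is a pair of paths with $r+1$ edges that overlap
in the middle edge.  Fix a lift of that edge.  The pairs of positive
measure are then cells of a matrix, and they contain no $(k+1)$-crossing.
So they fall into $k$ noncrossing sets.  The size of each set is at most
the number of occupied rows plus the number of occupied columns.  Summing
over the middle edge gives $q(2r+1)\leq2k\,q(r+1)$.  Therefore
$q(2^j+1)\leq(2k)^jq(2)$, and the measure has entropy zero.

In a stationary process of entropy zero, the past determines the future
almost surely \cite[Chapter~4]{Wal}.  Together with Lemma~\ref{l:null},
this gives a Borel function $\phi:I\to\mathcal N$ such that almost every
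chord $(i,j)\in I\times J$ with $i\in\Lambda$ lies in $\phi(i)$.
Approximate $\phi$, in the marginal measure on $I$, by a locally constant
function.  For large $T$ the approximation is constant on each block, and
the marked points still lying in blocks have small total marginal
measure.  The lemma follows.
\end{proof}

\section{Rectification}\label{s:rect}

In this section $V$ is finite, $x$ is a nonnegative weighting of its
chords, and $I,J$ are disjoint intervals.

\begin{defn}
Let $G_m(x;I,J)$ be the largest weight of a union of $m$ noncrossing
subsets of $I\times J$.  The \textbf{shape} $\lambda(x;I,J)$ has entries
$\lambda_m=G_m-G_{m-1}$.  The \textbf{pattern} $P(I|J)$ is the list of
the shapes $\lambda(x;I',J)$ for the initial segments $I'$ of $I$.  We
omit $x$ when it is understood.
\end{defn}

For integer weights, form a word in the alphabet $I$ as follows.  Read
$J$ backward, and for each $j$ write the letters $i$ in increasing order,
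with multiplicities $x(i,j)$.  Noncrossing sets correspond to weakly
increasing subwords, and crossings to strictly decreasing subwords.  By
Greene's theorem \cite{Gre}, $P(I|J)$ is the Gelfand--Tsetlin pattern of
the insertion tableau of the word.  So it records the Knuth class.  The
pattern $P(J|I)$ is that of the evacuated recording tableau.  The
standard properties of RSK \cite[Chapters~2--4 and Appendix~A]{Ful} now
read as follows.

\begin{prop}\label{p:rsk}\mbox{}
\begin{enumerate}
\item The shape $\lambda(I,J)$ is weakly decreasing.  Its number of
nonzero entries is the size of the largest crossing in
$(I\times J)\cap\supp x$.
\item The pair $(P(I|J),P(J|I))$ defines a PL homeomorphism from the
nonnegative weightings of $I\times J$ to the pairs of real nonnegative
Gelfand--Tsetlin patterns of equal shape.  It is bijective on integer
points.
\item $P(I|J)$ determines $\lambda(I',J)$ for every subinterval $I'$ of
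$I$.
\item If $J$ is divided into consecutive intervals $J_1,\dots,J_s$, then
the patterns $P(I|J_1),\dots,P(I|J_s)$ determine $P(I|J)$.
\end{enumerate}
\end{prop}

Parts 3 and 4 say that Knuth equivalence respects restriction to
intervals and concatenation.  Real weights cause no difficulty, here or
below.  All maps involved are continuous and linear on the cones of a
finite rational fan.  Equalities among such maps, implications between
equalities, and surjectivity onto a rational cone all follow from the
corresponding statements for integer points.

We also use the description of the maximal subsets of $I\times J$ with no
$(m+1)$-crossing \cite{HT}.  A \textbf{lattice path} is a sequence of
chords in which each step raises $i$ by one or lowers $j$ by one.  For
$m\leq\min(|I|,|J|)$, every maximal subset is a disjoint union of $m$
lattice paths and has $m(|I|+|J|-m)$ elements.  For larger $m$ it is all
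of $I\times J$.

A \textbf{diagonal} is the set of all chords in $I\times J$ with a given
value of $j-i$.  Write $\omega_\ell=(1,\dots,1,0,\dots)$, with $\ell$
ones.

\begin{lemma}\label{l:diag}
Adding $t$ to the weight of every chord on a diagonal of size $\ell$ adds
$t\omega_\ell$ to $\lambda(I,J)$.
\end{lemma}

\begin{proof}
Each diagonal $R$ is a crossing, so a maximal subset as above contains at
most $\min(m,|R|)$ of its chords.  These bounds add up to the size of the
subset, so all are attained.  Hence $G_m$ increases by $t\min(m,\ell)$.
\end{proof}

There is exactly one pattern of a given shape $\lambda$ for which the
$i$th vertex has total weight $\lambda_i$ for all $i$.  It is called the
Yamanouchi pattern.

\begin{defn}
Let $V=I\sqcup J$, and suppose that $\lambda(I,J)$ has at most $k$
nonzero entries.  The \textbf{rectification} $r_Ix$ is obtained as
follows.  Replace $I$ by an interval of $k$ new vertices, still called
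$I$, with no weight inside it.  Keep the weights inside $J$.  Choose the
weights on $I\times J$ so that $P(J|I)$ is unchanged and $P(I|J)$ is
Yamanouchi.  We say $x$ is \textbf{rectified at} $I$ if $r_Ix=x$.
\end{defn}

Thus $x$ is rectified at an interval $I$ of size $k$ exactly when it has
no weight inside $I$ and the $i$th vertex of $I$ has total weight
$\lambda_i(I,J)$ for each $i$.  Final segments of Yamanouchi words are
Yamanouchi.  So for every initial segment $J'$ of $J$,
\begin{equation}\label{e:rect}
 \sum_{j\in J'}(r_Ix)(i,j)=\lambda_i(x;I,J').
\end{equation}

\begin{lemma}\label{l:rect}
Rectifications of diagrams are diagrams, and they have the following
properties.
\begin{enumerate}
\item If $V=I\sqcup J$, then $x\mapsto(r_Ix,r_Jx)$ is a PL homeomorphism
from $D(V)$ to the set of pairs of diagrams, rectified at $I$ and $J$
respectively, with the same shape $\lambda(I,J)$.  It is bijective on
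integer points.
\item If $I'\subseteq I$, then $r_Ir_{I'}=r_I$.  For disjoint intervals
$I$ and $J$, the shape $\lambda(I,J)$ is unchanged by rectifying an
interval that lies in $I$, lies in $J$, or is disjoint from both.
\item Rectifications at disjoint intervals commute.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V=I\sqcup J$.  No crossing contains both a chord inside $I$ and a
chord inside $J$.  The chords of $I\times J$ that cross every member of a
given set of chords inside $J$ are those ending in a certain subinterval
of $J$.  By Proposition~\ref{p:rsk}, the size of the largest crossing of
positive weights among them depends only on $P(J|I)$.  Therefore a
weighting whose shape has at most $k$ nonzero entries is a diagram if and
only if both of its rectifications are.  Part~1 now follows from
Proposition~\ref{p:rsk}.2.

For part~2, let $I'\subseteq I$ and let $J$ be any interval disjoint from
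$I$.  Rectifying $I'$ preserves $P(J|I')$ by Proposition~\ref{p:rsk}.3,
and hence preserves $P(J|I)$ by Proposition~\ref{p:rsk}.4.  This gives
both assertions, the case of a disjoint interval being trivial.

For part~3 we may take integer weights.  Write $V=I,A,I',B$ in cyclic
order, where $A$ or $B$ may be empty.  By \eqref{e:rect} and part~2, the
diagrams $r_Ir_{I'}x$ and $r_{I'}r_Ix$ agree outside $I\times I'$.  The
word of $I$ against its complement factors as $w_Bw_{I'}w_A$.  Rectifying
$I'$ replaces $w_{I'}$ by a Knuth equivalent word.  Rectifying $I$
applies crystal raising operators until the word is Yamanouchi, since
these operators preserve the recording tableau.  Raising operators commute
with Knuth moves \cite[Section~5.5]{LLT}.  So $P(I|I')$ is the same in
$r_Ir_{I'}x$ as in $r_Ix$.  By Proposition~\ref{p:rsk}.3 it is also the
same in $r_{I'}r_Ix$.  By symmetry the two composites have the same
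$P(I'|I)$, and so they agree on $I\times I'$.
\end{proof}

The constant in the next lemma does not depend on $|V|$.  This is what
permits passage to infinite sets of chords.

\begin{lemma}\label{l:lip}
Divide $V$ into $s\geq2$ intervals, and let $r$ rectify some of them.  If
$x,x'\in D(V)$, then $rx$ and $rx'$ differ by at most
$(4k^2s)^s\|x-x'\|_1$ on each chord joining two different intervals.
\end{lemma}

\begin{proof}
For a signed weighting $z$, let $\|z\|$ be the largest absolute value of
its sum along a lattice path in a product of two of the $s$ intervals.
Then $\|z\|\leq\|z\|_1$, and a single chord is a lattice path.  So it
suffices to show that one rectification $r_I$ multiplies $\|x-x'\|$ by at
most $4k^2s$.

Let $J'$ be an initial segment of the complement of $I$, and let
$m\leq k$.  Then $G_m(I,J')$ is a maximum of sums over at most $k$
disjoint lattice paths, each of which splits into at most $s$ paths of
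the kind above.  Its values at $x$ and $x'$ therefore differ by at most
$ks\|x-x'\|$.  By \eqref{e:rect}, the weight from one new vertex to a
subinterval is a signed sum of four such numbers.  A lattice path at the
new interval $I$ consists of at most $k$ pieces of this form.  The other
paths are unaffected.
\end{proof}

\section{Labeled currents}\label{s:label}

For a patch $T$, let $V_T$ be the cyclically ordered set with $k$
consecutive vertices $(A,1),\dots,(A,k)$ for each block $A$, and one
vertex $(A,1)$ for each other part $A$.  We identify an interval that is
a union of parts with the corresponding interval of $V_T$.  Let
$X_T\subseteq D(V_T)$ consist of the diagrams rectified at every block.
For $T'\supseteq T$, rectifying at all blocks of $T$ defines
\[
 r_T:D(V_{T'})\to X_T .
\]
This map depends only on the weights of chords meeting $T$.
Lemma~\ref{l:rect} gives $r_Tr_{T'}=r_T$.

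\begin{defn}
Let $C$ be the set of $\Gamma$-invariant families $c=(x_\tau)$, with
$x_\tau\in X_\tau$ for each tile $\tau$, that satisfy the following
\textbf{matching condition}.  For each lifted cut, the two adjacent tiles
give the same shape $\lambda(A,A^c)$ to their blocks $A$ beyond that cut.
\end{defn}

Since there are finitely many orbits of tiles, $C$ is a finite union of
rational polyhedral cones.  Glue the tiles of a patch one at a time, using
Lemma~\ref{l:rect}.1.  By Lemma~\ref{l:rect}.2, the property of being
rectified at a block is unaffected by rectifying a disjoint interval.  So
each $c\in C$ determines a unique $x_T=x_T(c)\in X_T$ with
$r_\tau x_T=x_\tau$ for all $\tau\subseteq T$.  It is a PL function of
$c$, and uniqueness gives $r_Tx_{T'}=x_T$.

In particular, the numbers $G_m(c;A,B)=G_m(x_T;A,B)$ do not depend on
$T$, as long as the intervals $A$ and $B$ are unions of parts of $T$.
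Neither does the total weight $G_k(c;A,B)$.  These total weights are the
masses of a current $f(c)$.  It is a $k$-current, because the $2k+2$ ends
of a $(k+1)$-crossing lie in distinct parts of some patch.  We now
determine what else $c$ contains.

\begin{defn}
A \textbf{labeled current} is a sequence of currents
$\nu=(\mu_1\geq\dots\geq\mu_k)$ such that
\begin{enumerate}
\item[(i)] $\mu_m$ vanishes on the chords with a marked end for
$m\geq2$, and
\item[(ii)] if chords $e_i\in\supp\mu_{m_i}$ cross pairwise, then
$\sum_im_i\leq k$.
\end{enumerate}
Put $\mu_{\leq m}=\mu_1+\dots+\mu_m$.  We call $\nu$ a \textbf{labeling}
of the $k$-current $\mu=\mu_{\leq k}$.
\end{defn}

One should think of a leaf of $\mu_m-\mu_{m+1}$ as $m$ copies of a
geodesic that cross each other.

\begin{example}
Every $k$-current has the labeling $(\mu,0,\dots,0)$.  The labelings of a
simple closed geodesic of weight $1$ are the sequences
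$t_1\geq\dots\geq t_k\geq0$ with sum $1$.  They form a simplex of
dimension $k-1$.
\end{example}

Given $c\in C$ and a box $A\times B$, set
\begin{equation}\label{e:mu}
 \mu_{\leq m}(A\times B)=\lim_T\sum_{A'\subseteq A,\ B'\subseteq B}
 G_m(c;A',B'),
\end{equation}
where $A'$ and $B'$ run over parts of $T$.  The sums increase with $T$,
since $G_m$ is subadditive, and they are bounded by the mass of the box.
The limit is finitely additive on compact open sets, so it defines a
current.  The successive differences form a labeling $\nu(c)$ of $f(c)$.
Indeed, they decrease because shapes do.  Condition~(i) holds because
chords at one vertex do not cross.  For~(ii), enclose the $e_i$ in boxes
whose sides are distinct parts of a patch.  For large $T$, the support of
$x_T$ has an $m_i$-crossing in the $i$th box, and the union of these is a
crossing.

\begin{thm}\label{t:label}
The map $c\mapsto\nu(c)$ is a bijection from $C$ to the set of labeled
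currents.  Its inverse is continuous for the topology of total variation
on compact sets.
\end{thm}

The proof follows two lemmas.  For a labeled current $\nu$, let
$y_T=y_T(\nu)$ give the weight $\mu_m(A\times B)$ to the chord of $V_T$
joining $(A,m)$ and $(B,m)$, and weight zero to all other chords.

\begin{lemma}
The weighting $y_T$ is a diagram.
\end{lemma}

\begin{proof}
Take an $s$-crossing in its support, with ends $v_1,\dots,v_{2s}$ in
cyclic order.  Its chords are $e_i=\{v_i,v_{i+s}\}$, indexed modulo $s$.
Link $e_i$ to $e_{i+1}$ if $v_i,v_{i+1}$ lie in one part, or if
$v_{i+s},v_{i+s+1}$ do.  The label $m$ strictly increases along a link.
So the links divide the chords into runs, and the last label of a run is
at least its size.

For the last chord of each run, joining $(A,m)$ and $(B,m)$ say, choose a
chord in $(A\times B)\cap\supp\mu_m$.  Different runs use different
parts, so the chosen chords cross pairwise.  Condition~(ii) gives
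$s\leq k$.
\end{proof}

Fix a patch $T_0$.  A superscript $0$ on a measure or a diagram will
denote its restriction to the chords meeting $T_0$.

\begin{lemma}\label{l:approx}
Let $\nu$ be a labeled current, $T\supseteq T_0$, and $x\in X_T$.
Suppose that $G_m(x;A,B)\leq\mu^0_{\leq m}(A\times B)$ for all $m\leq k$
and all distinct parts $A,B$ of $T$.  Put
\[
 \epsilon(x)=\sum_{m=1}^k\sum_A
 \big(\mu^0_{\leq m}(A\times A^c)-G_m(x;A,A^c)\big).
\]
Then, for a constant $\kappa$ depending only on $k$,
\[
 \sum_{m,A,B}\big(\mu^0_{\leq m}(A\times B)-G_m(x;A,B)\big)
 \leq\epsilon(x)
 \quad\text{and}\quad
 \|x-y_T^0\|_1\leq\kappa\,\epsilon(x).
\]
\end{lemma}

\begin{proof}
Let $R_m(A,B)$ be the weight joining the first $m$ vertices of $A$ to
$B$.  Then $R_m(A,B)\leq G_m(A,B)$.  Because $x$ is rectified,
$\sum_BR_m(A,B)=G_m(A,A^c)$.  Hence
\[
 \epsilon(x)=\sum_{m,A,B}\big(\mu^0_{\leq m}(A\times B)-G_m(A,B)\big)
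 +\sum_{m,A,B}\big(G_m(A,B)-R_m(A,B)\big),
\]
and every term is nonnegative.  This proves the first inequality.

The restriction of $x$ to $A\times B$ is a matrix with at most $k$ rows
and columns.  If $\sum_m(2G_m(A,B)-R_m(A,B)-R_m(B,A))$ vanishes, then
both its patterns are Yamanouchi.  By Proposition~\ref{p:rsk}.2 it is
then the diagonal matrix with entries $\lambda(A,B)$.  This sum and the
$\ell^1$ distance to that diagonal matrix are nonnegative functions of
the matrix, linear on the cones of a common finite fan.  Comparing them on
its rays bounds the distance by a constant times the sum.  Finally, the
first inequality bounds the total distance from these diagonal matrices
to $y_T^0$ by $2\epsilon(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:label}]
We show that the inverse is given by
\begin{equation}\label{e:inv}
 x_{T_0}=\lim_T\,r_{T_0}y_T(\nu).
\end{equation}
For a part $A$ of a patch containing $T_0$, let $J_A$ be the complement
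of the part of $T_0$ containing $A$.

First let $c\in C$ and $\nu=\nu(c)$.  Put $x=r_T(x_T^0)$.  It satisfies
the hypothesis of Lemma~\ref{l:approx} by \eqref{e:mu}, and
$G_m(x;A,A^c)=G_m(c;A,J_A)$.  Given $\eta>0$, use \eqref{e:mu} to choose
$T_1\supseteq T_0$ such that for each $m$ the sum of $G_m(c;A_1,B)$, over
parts $A_1$ and $B\subseteq J_{A_1}$ of $T_1$, is within $\eta$ of twice
the total mass of $\mu^0_{\leq m}$.  Let $A$ be a part of
$T\supseteq T_1$, and let $B\subseteq J_A$ run over parts of $T_1$.  If
$A$ is a marked point, then $G_m(c;A,J_A)=\sum_BG_m(c;A,B)$.  If $A$ is a
block, then using only the box $A\times B$ of greatest mass gives
\[
 G_m(c;A,J_A)\ \geq\ \sum_BG_m(c;A,B)-
 \min_B\mu\big(A\times(J_A\minus B)\big).
\]
Sum over $A$.  The first terms total at least $\sum G_m(c;A_1,B)$, by
subadditivity.  The sum of the second terms tends to zero by
Lemma~\ref{l:det}.  Since $\eta$ is arbitrary, $\epsilon(x)\to0$.  As
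$r_{T_0}x=x_{T_0}$, Lemmas~\ref{l:approx} and~\ref{l:lip} give
\eqref{e:inv}.  Thus $\nu(c)$ determines $c$.

Now let $\nu$ be any labeled current.  For $T'\supseteq T\supseteq T_0$
put $x=r_T(y^0_{T'})$.  Subadditivity of $G_m$ verifies the hypothesis of
Lemma~\ref{l:approx}.  Marked points contribute zero to $\epsilon(x)$.
For each block $I$ of $T_0$, divide $(I\times I^c)\cap\supp\mu$ into $k$
noncrossing Borel sets.  Let $N$ be one of them, and let $A\subseteq I$
be a block of $T$.  The chords of $y_{T'}$ with a fixed label whose boxes
intersect $N$ do not cross.  Taking the labels $1,\dots,m$ gives
\[
 G_m(x;A,A^c)\geq\mu_{\leq m}\big((A\times J_A)\cap N\big).
\]
By Lemma~\ref{l:det}, $\epsilon(x)$ tends to zero as $T$ grows, uniformly
in $T'$.

Lemmas~\ref{l:approx} and~\ref{l:lip} now show that $r_{T_0}y_{T'}$ is
uniformly close to $r_{T_0}y_T$.  So the limit \eqref{e:inv} exists.  The
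limits for the various $T_0$ are $\Gamma$-invariant and compatible under
rectification, so they come from a point $c\in C$.  Let $T'$ and then $T$
grow in the first inequality of Lemma~\ref{l:approx}.  Comparison with
\eqref{e:mu} gives $\nu(c)=\nu$.  The continuity assertion follows from
\eqref{e:inv} and Lemma~\ref{l:lip}.
\end{proof}

\begin{cor}\label{c:fiber}
For every $k$-current $\mu$, the fiber $f^{-1}(\mu)\subseteq C$ is
nonempty, compact and contractible.
\end{cor}

\begin{proof}
Suppose there are $N$ disjoint invariant Borel sets of chords of positive
measure.  Scale $\mu$ on each by a factor in $[0,1]$, and use labelings
of the form $(\mu',0,\dots,0)$.  By Theorem~\ref{t:label}, this embeds an
$N$-cube in $C$.  So $N\leq\dim C$.  The bounded invariant functions,
modulo $\mu$-null sets, therefore form a finite-dimensional vector space.

The densities $d\mu_m/d\mu$ thus identify the labelings of $\mu$ with a
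bounded subset $F$ of a finite-dimensional space.  It is closed, since a
failure of (ii) is witnessed by the positivity of finitely many masses of
boxes.  It is star-shaped about $(\mu,0,\dots,0)$, since
$\supp\mu_1=\supp\mu$ and so no support grows as a labeling moves toward
that point.  By Theorem~\ref{t:label}, the compact set $F$ maps
continuously and bijectively onto $f^{-1}(\mu)$.
\end{proof}

\section{Spheres}\label{s:sphere}

We identify $C$ with the set of labeled currents.  Let $L\subseteq C$
consist of the labelings of $k$-laminations.  By Lemma~\ref{l:null}.2, it
is defined by the vanishing of the masses of finitely many boxes.  So it
too is a finite union of rational polyhedral cones.

Define the \textbf{size} of a current by choosing one tile from each
orbit and adding the masses of the chords meeting them.  The size of
$f(c)$ is the sum of the coordinates of $c$.  Let $\Sigma\subseteq L$ be
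the compact polyhedron where it equals $1$, so that $L$ is the cone on
$\Sigma$.  Identify $\PML_k(S)$ with the $k$-laminations of size $1$.

\begin{lemma}\label{l:split}
Adding irrelevant chords defines a PL homeomorphism
\[
 L\times\RR_{\geq0}^{k(n+u)}\to C.
\]
The coordinates on the orthant are the masses of the short arcs and the
numbers $\mu_m(e)-\mu_{m+1}(e)$ for unmarked lines $e$, where
$\mu_{k+1}=0$.
\end{lemma}

\begin{proof}
An unmarked line crosses nothing.  A chord that crosses a short arc ends
at one of fewer than $k$ marked points, and has label $1$ by (i).  Thus
irrelevant chords never violate (ii), and the map is a bijection.  It is
positively homogeneous, so it remains to show that it is continuous and
PL.

Let $\nu\in L$, and let $p$ be a point of the orthant.  Fix a tile
$\tau$.  Choose a patch $T$ that contains all short arcs meeting $\tau$
and satisfies Lemma~\ref{l:null}.2 for all unmarked lines $e$ meeting
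$\tau$.  For $T'\supseteq T$, consider the chords of $y_{T'}(\nu+p)$ that
meet $\tau$.  The blocks of $T'$ containing the ends of $e$ carry only
the chords that come from $e$.  Move these chords to $2k$ new vertices
inserted between those two blocks, and count $k$ of the new vertices in
each adjacent block of $\tau$.  This only inserts isolated vertices, so
it does not affect $r_\tau$.

The irrelevant chords meeting $\tau$ now form a diagram $z(p)$ that is
linear in $p$, independent of $T'$, and disjoint from the blocks of $T$.
Rectifying those blocks first and using \eqref{e:inv} gives
\[
 x_\tau(\nu+p)=r_\tau\big(x_T(\nu)+z(p)\big),
\]
which is a PL function of $(\nu,p)$.
\end{proof}

Fix positive numbers $p_1,\dots,p_k$.  Let $z_T\in D(V_T)$ give weight
$p_\ell$ to every irrelevant chord of $V_T$ of length $\ell$, and weight
zero to the relevant chords.  By Lemma~\ref{l:diag}, every block $A$ has
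$\lambda(z_T;A,A^c)=2\sum_\ell p_\ell\omega_\ell$.  So the diagrams
$r_\tau z_\tau$ define a point $c_0\in C$.

\begin{lemma}\label{l:base}
In the decomposition of Lemma~\ref{l:split}, the point $c_0$ lies in
$\{0\}\times\RR_{>0}^{k(n+u)}$.
\end{lemma}

\begin{proof}
Consider the same weighting on any set $I\sqcup J$ with $|I|\geq k$ and
$|J|\geq2k$.  We claim that its rectification at $I$ does not depend on
$|I|$.  The weights inside $J$ do not.  The support in $I\times J$
consists of two triangles, one ending in the first $k$ vertices of $J$
and one in the last $k$.  An initial segment $J'$ with $|J'|\leq k$ sees
only the first triangle.  If $|J'|\geq k$, then by Lemma~\ref{l:diag} the
shape $\lambda(I,J')$ is $\sum p_\ell\omega_\ell$ plus the shape of the
portion of the second triangle in $I\times J'$.  In both cases it is
independent of $|I|$, proving the claim.

Apply the claim to the three blocks of a tile $\tau\subseteq T$ in turn,
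using Lemma~\ref{l:rect}.3.  This gives $r_\tau z_T=r_\tau z_\tau$, and
hence $x_T(c_0)=r_Tz_T$.  A relevant chord of $\Omega$ lies in a box
whose two parts have at least $k$ vertices of $V_T$ between them on each
side.  That box has mass zero.  A short arc of length $\ell$ has mass
$p_\ell$.  Every box containing an unmarked line $e$ has shape
$\sum p_\ell\omega_\ell$, so \eqref{e:mu} gives
$\mu_m(e)-\mu_{m+1}(e)=p_m$.
\end{proof}

We shall use the following standard fact three times.  If a product of
polyhedra is a PL manifold near a point, then so is each factor.  Indeed,
the link in the product is the join of the links in the factors, and each
factor of a join is the link of a simplex in it.

\begin{thm}\label{t:PL}
The polyhedron $\Sigma$ is a PL sphere of dimension $d-1$.  Moreover, for
generic $p_1,\dots,p_k$, the map $C\to(\RR^k)^{3|\chi|}$ recording the
shapes at the cuts is open near $c_0$.
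\end{thm}

\begin{proof}
Let $\tau$ be a tile with $n_\tau$ marked points.  By
Theorem~\ref{t:KM}, near $z_\tau$ the space $D(V_\tau)$ is a PL manifold
of dimension $k(4k-1+2n_\tau)$.  Let
$\lambda_\tau:D(V_\tau)\to(\RR^k)^3$ record the shapes of the three
blocks.

For consecutive blocks $A,B$ and $\ell\leq k$, consider the chords of
length $\ell$ whose short side passes over at least one of the gaps
between the last vertex of $A$ and the first vertex of $B$.  None of them
touches the third block.  By Lemma~\ref{l:diag}, adding $t$ to all their
weights adds $t\omega_\ell$ to the shapes of both $A$ and $B$.  The
resulting $3k$ vectors
\[
 (\omega_\ell,\omega_\ell,0),\qquad(0,\omega_\ell,\omega_\ell),\qquad
 (\omega_\ell,0,\omega_\ell)
\]
form a basis of $(\RR^k)^3$.  Near $z_\tau$ these translations preserve
$D(V_\tau)$ for small $t$ of either sign.  They therefore identify
$D(V_\tau)$ locally with $F_\tau\times(\RR^k)^3$, where $F_\tau$ is the
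fiber through $z_\tau$ and $\lambda_\tau$ is the second projection.  In
particular $F_\tau$ is a PL manifold near $z_\tau$.

Take one tile from each orbit, and let $E\subseteq\prod_\tau D(V_\tau)$
be defined by the matching condition, without requiring the diagrams to
be rectified.  Near $z=(z_\tau)$ we have
\begin{equation}\label{e:E}
 E\ \cong\ \prod_\tau F_\tau\times(\RR^k)^{3|\chi|}.
\end{equation}
So near $z$ the space $E$ is a PL manifold of dimension
$k(8k-5)|\chi|+2kn$.

Rectification maps $E$ to $C$ and $z$ to $c_0$.  By Lemma~\ref{l:rect}.1,
it forgets exactly two things at each of the $6|\chi|$ blocks $A$: the
$\binom k2$ weights inside $A$, and the pattern $P(A|A^c)$.  These are
arbitrary apart from the shape of the pattern, because $2k$ vertices
support no $(k+1)$-crossing.

The shape is a linear function on the cone of Gelfand--Tsetlin patterns.
Choose the $p_\ell$ so that $2\sum p_\ell\omega_\ell$ avoids the images of
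all faces whose image has dimension less than $k$.  A pattern of this
shape lies in the relative interior of a face whose span maps onto
$\RR^k$.  Translation along that face identifies the cone locally with
the product of $\RR^k$ and a Gelfand--Tsetlin polytope of dimension
$\binom k2$.  Thus near $z$ the space $E$ is the product of $C$ with a
convex polyhedron of dimension $6|\chi|k(k-1)$, compatibly with the
shapes at the cuts.

The openness assertion now follows from \eqref{e:E}.  It also follows
that near $c_0$ the space $C$ is a PL manifold of dimension
\[
 k(8k-5)|\chi|+2kn-6k(k-1)|\chi|=k(2k+1)|\chi|+2kn.
\]
By Lemmas~\ref{l:split} and~\ref{l:base}, near its apex the cone $L$ is a
PL manifold whose dimension is smaller by $k(n+u)$, and so equals $d$.
The link of the apex is $\Sigma$.
\end{proof}

To pass from $\Sigma$ to currents we use the following results.  A
continuous surjection between compact metric spaces is
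\textbf{cell-like} if its fibers have trivial shape in the sense of
Borsuk, which holds when they are contractible.  A metric space has the
\textbf{disjoint discs property} if any two maps of a $2$-disc into it
can be uniformly approximated by maps with disjoint images.

\begin{thm}\label{t:CE}
Let $f:Z\to Y$ be a cell-like map from a compact manifold onto a metric
space of finite covering dimension.
\begin{enumerate}
\item {\rm(\cite{Lac}, \cite[Sections~16--17]{Dav})} The map
$f^{-1}(U)\to U$ is a homotopy equivalence for every open $U\subseteq Y$.
Every map from a finite polyhedron to $Y$ is a uniform limit of maps that
factor through $f$.
\item {\rm(Edwards \cite{Edw}, \cite[Section~24]{Dav})} If $\dim Z\geq5$
and $Y$ has the disjoint discs property, then $f$ is a uniform limit of
homeomorphisms.
\end{enumerate}
\end{thm}

\begin{thm}\label{t:main}
Let $S$ be a compact connected oriented surface with nonempty boundary,
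$\chi<0$, and finitely many marked boundary points.  Let $k\geq1$ and
$d=k(n-u)-k(2k+1)\chi$.
\begin{enumerate}
\item The space $\PML_k(S)$ is a finite-dimensional cell-like image of
$\mathbb S^{d-1}$, and is homotopy equivalent to $\mathbb S^{d-1}$.
\item If $3g+b\geq6$, then $\PML_k(S)$ is homeomorphic to
$\mathbb S^{d-1}$.
\end{enumerate}
\end{thm}

\begin{proof}
The mass of each box is a PL function on $\Sigma$.  So
$f:\Sigma\to\PML_k(S)$ is continuous, and it is cell-like by
Corollary~\ref{c:fiber}.  Fix a triangulation of $\Sigma$ and enumerate
the boxes.  Scale the mass of the $j$th box by a positive constant, so
that as a function on $\Sigma$ it is bounded by $2^{-j}$ and is
$2^{-j}$-Lipschitz on each simplex.  The scaled masses embed the compact
space $\PML_k(S)$ in $\ell^1$, as a finite union of Lipschitz images of
simplices.  Its Hausdorff dimension is thus at most $d-1$, and so is its
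covering dimension \cite[Chapter~VII]{HW}.  Part~1 follows from
Theorems~\ref{t:PL} and~\ref{t:CE}.1.

Now assume $3g+b\geq6$.  For a current $\mu$, let
$w(\mu)\in\RR^{3|\chi|}$ record, for each cut, the mass of the chords
separated by one of its lifts.  On $C$, each coordinate of $wf$ is the
sum of the entries of the shape at that cut.  So $wf$ is open near $c_0$
by Theorem~\ref{t:PL}.

Each boundary component gives a vector in $\RR^{3|\chi|}$ that counts the
ends of the cuts on it.  Let $W$ be the span of these $b$ vectors, and let
$\bar w$ be $w$ modulo $W$.  Because of where we put the ends of the cuts,
an irrelevant chord passes all the ends on its boundary component equally
often.  So $\bar w$ vanishes on currents carried by irrelevant chords.  By
Lemmas~\ref{l:split} and~\ref{l:base}, the map
$\bar wf:L\to\RR^{3|\chi|}/W$ is open near the apex, and by homogeneity
it is open everywhere.  Its target has dimension at least
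\[
 3|\chi|-b=6g-6+2b\geq6.
\]
Triangulate $\Sigma$ so that $\bar wf$ is affine on each simplex.
Openness forces it to have full rank on the cone over each facet, and
hence rank at least $5$ on each facet.  In particular $\dim\Sigma\geq5$.

Take two maps of a disc to $\PML_k(S)$.  By Theorem~\ref{t:CE}.1 they can
be approximated by $f\phi$ and $f\psi$, where $\phi$ and $\psi$ are PL
maps to $\Sigma$.  The image of $\bar wf\phi$ is a polyhedron of dimension
at most $2$.  By the rank bound, its preimage in $\Sigma$ is a
subpolyhedron of codimension at least $3$.  By general position, an
arbitrarily small change of $\psi$ makes it avoid this subpolyhedron
\cite[Chapter~5]{RS}.  Then $\bar wf\phi$ and $\bar wf\psi$ have disjoint
images, and so do $f\phi$ and $f\psi$.  This is the disjoint discs
property, and Theorem~\ref{t:CE}.2 gives part~2.
\end{proof}

For $k=1$ every $k$-current has just one labeling.  In that case $f$ is
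itself a homeomorphism, and we recover Thurston's theorem for bordered
surfaces with no condition on $3g+b$.

\section{Combinatorics of arcs and curves}\label{s:arc}

Like Thurston's sphere, $\PML_k(S)$ is the completion of a set of finite
objects.

\begin{prop}
The finite weighted systems of arcs and closed geodesics whose lifts are
relevant and contain no $(k+1)$-crossing are dense in $\PML_k(S)$.
\end{prop}

\begin{proof}
The rays through integer points are dense in $L$.  If $c$ is an integer
point, then so is every $x_T(c)$, by Lemma~\ref{l:rect}.1.  Thus $f(c)$
gives integer mass to every box, and it is a sum of atoms with finitely
many in each box.  These atoms form finitely many orbits.  By
Lemma~\ref{l:null}.1, an atom that is not an arc has both ends in
$\Lambda$.  It meets infinitely many tiles, while only finitely many of
its translates meet each tile.  So it has a nontrivial stabilizer, and it
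covers a closed geodesic.
\end{proof}

\begin{defn}
The \textbf{multi-arc complex} $\Delta_k(S)$ is the simplicial complex
whose faces are the finite sets of orbits of relevant arcs with no
$(k+1)$-crossing in their union.
\end{defn}

This is the complex of multitriangulations of $S$; compare \cite{STYZ}.
The same definition on a disc gives $\Delta_{n,k}$.

\begin{thm}
If $\chi<0$ and $n\geq1$, then $\Delta_k(S)$ is contractible for every
$k\geq1$.
\end{thm}

\begin{proof}
For a vertex $e$ of $\Delta_k(S)$, let $U_e\subseteq\PML_k(S)$ be the set
where the arcs of $e$ have positive mass.  It is open, because arcs are
isolated chords.  A finite intersection $\bigcap_{e\in F}U_e$ is nonempty
exactly when $F$ is a face.  It is then star-shaped about the normalized
counting measure on the arcs of $F$.  By the nerve theorem, $\Delta_k(S)$
is homotopy equivalent to $U=\bigcup_eU_e$.  By Theorems~\ref{t:CE}.1
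and~\ref{t:main}.1, $U$ is homotopy equivalent to $f^{-1}(U)$.

Let $K=\Sigma\minus f^{-1}(U)$.  By Lemma~\ref{l:null}.1, $K$ consists of
the points for which every marked vertex is isolated in every $x_\tau$.
Delete these vertices, and apply Lemma~\ref{l:split} and
Theorem~\ref{t:PL} to the surface with its marked points forgotten.  The
$b-u$ formerly marked boundary components may carry mass, and the other
$u$ may not.  So the cone on $K$ is PL homeomorphic to the product of a
Euclidean space with $\RR_{\geq0}^{k(b-u)}$, with the apex at the origin.
Since $b>u$, the polyhedron $K$ is a PL ball.

A regular neighborhood of $K$ in the PL sphere $\Sigma$ is therefore a
ball, and so is the closure of its complement \cite[Chapter~3]{RS}.  The
latter is a deformation retract of $\Sigma\minus K=f^{-1}(U)$.
\end{proof}

\section{Open problems}\label{s:open}

The proof of Theorem~\ref{t:PL} uses the boundary of $S$ twice: the tiles
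form a tree, and irrelevant chords move the apex of $L$ to a point where
the matching conditions are transverse.

\begin{question}
For a closed oriented surface of genus $g\geq2$, is $\PML_k(S)$ a sphere
of dimension $k(2k+1)(2g-2)-1$?
\end{question}

The hypothesis $3g+b\geq6$ was needed only to apply Edwards' theorem.

\begin{question}
Does Theorem~\ref{t:main}.2 hold when $(g,b)$ is $(0,3)$, $(0,4)$,
$(0,5)$, $(1,1)$ or $(1,2)$?
\end{question}

Every link in a subword complex is a ball or a sphere.  On a surface,
links can be infinite.

\begin{question}
Which homotopy types occur among the links of faces of $\Delta_k(S)$?
\end{question}

\end{document}
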